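\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{caveat}[theorem]{Caveat}
\newtheorem{question}[theorem]{Question}
\newtheorem{outline}[theorem]{Outline}
\numberwithin{equation}{section}

\newcommand{\cc}{\mathbb C}
\newcommand{\rr}{\mathbb R}
\newcommand{\zz}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{d\mathrm{vol}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
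\DeclareMathOperator{\Char}{char}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}

\begin{document}

\title{Harmonic Maps to Buildings and the Length--Area Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Katzarkov, Noll, Pandit and Simpson proposed that harmonic maps to buildings should do for spectral curves what the tree of leaves does for a quadratic differential. Much of Teichm\"uller theory rests on one property of these trees, the length--area inequality of Gr\"otzsch, Reich--Strebel and Minsky. We prove this inequality, with its sharp constant, for spectral curves of every rank.

Let $\phi$ be a spectral curve over a compact Riemann surface $X$, and let $Y$ be any other complex structure on the same surface. We show that the square root of the $Y$-energy of the WKB monodromy has a growth rate $\nu_Y(\phi)$, in the sense of convergence in measure, and that $\nu_Y(\phi)\nu_Y(i\phi)$ is at least the area of the spectral curve. Equality holds for $Y=X$. As a consequence, the real and imaginary parts of any spectral curve, even a singular or non-reduced one, define an equivariant surface of globally least area in a product of two buildings. The proof uses the Goldman symplectic form in place of the trajectories of the classical argument.
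\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a compact Riemann surface of genus at least two, with fundamental group $\Gamma$, and fix $r\geq 2$. Nonabelian Hodge theory \cite{Hit87a,Cor88,Sim92} identifies two moduli spaces:
\begin{itemize}
\item[---] the \emph{Betti} space $M_B$ of representations $\Gamma\to\SL_r\cc$, which depends only on the topology of $X$;
\item[---] the \emph{Dolbeault} space $M_{Dol}$ of Higgs bundles $(\cE,\varphi)$, which depends on the complex structure.
\end{itemize}
The second carries the Hitchin map $\Char:M_{Dol}\to\A=\bigoplus_{k=2}^rH^0(X,K_X^k)$. We regard a point $\phi\in\A$ as a multivalued holomorphic $1$-form $(\phi_1,\dots,\phi_r)$, whose graph is the spectral curve $\Sigma_\phi\subset T^*X$. Multiplying all the $\phi_j$ by $z\in\cc^*$ gives a point $z\phi$. The \emph{area} of the spectral curve is
\[
\|\phi\|^2=\frac i2\int_X\sum_j\phi_j\wedge\overline{\phi_j}.
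\]

In \cite{KNPS15}, a family of connections with leading term $t\varphi$ was shown to produce, as $t\to\infty$, a $\Gamma$-equivariant harmonic map from the universal cover $\widetilde X$ to a building, with differential $\re\phi$. The aim was a higher rank version of the space of leaves of a quadratic differential, and with it a higher rank version of Thurston's theory. The tree of leaves is useful in that theory because it allows one to compare \emph{different} complex structures. This comparison is the subject of the present paper.

\subsection{Trees and the classical inequality}

Let $q$ be a holomorphic quadratic differential on $X$, with vertical and horizontal measured foliations $F$ and $F'$. For every other complex structure $Y$, the extremal lengths satisfy
\begin{equation}\label{minsky}
\Ext_Y(F)\,\Ext_Y(F')\ \geq\ \Big(\int_X|q|\Big)^2,
\end{equation}
with equality for $Y=X$. This is the length--area inequality in the form given by Gardiner--Masur \cite{GM91} and Minsky \cite{Min93}. It is a close relative of the main inequality of Reich--Strebel \cite{RS74}, and the same principle underlies Teichm\"uller's uniqueness theorem and Kerckhoff's distance formula \cite{Ker80}. Since extremal length is the energy of a harmonic map to a tree, \eqref{minsky} implies that $\widetilde X$ is a surface of least area in the product of its two trees of leaves; see \cite{Wen07}.

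The classical proof compares lengths along the leaves, and uses the fact that a vertical and a horizontal leaf in $\widetilde X$ cross at most once. For $r\geq3$ the leaves are replaced by spectral networks, whose lines collide and create new lines, and this argument is no longer available.

\subsection{The energy exponent of a WKB problem}

Throughout, $Y$ denotes a smooth complex structure on the oriented surface underlying $X$. Given a flat connection $\nabla$ with monodromy $\rho$, a hermitian metric $K$ splits it as $\nabla=D_K+\Psi_K$, with $D_K$ unitary and $\Psi_K$ a hermitian $1$-form. Put
\[
N_Y(\rho)^2=\inf_K\int|\Psi_K|_Y^2 .
\]
The integrand uses the Hilbert--Schmidt norm and the conformal structure $Y$. Thus $N_Y(\rho)^2$ is the least Dirichlet integral of a $\rho$-equivariant map $\widetilde Y\to\SL_r\cc/\SU_r$.

Let $\A^\circ\subset\A$ be the locus of smooth spectral curves, and let $M^\circ=\Char^{-1}(\A^\circ)$. For $m=(\cE,\varphi)\in M^\circ$, let $D$ be the Chern connection of the metric solving Hitchin's equation. We use the Riemann--Hilbert WKB problem in the version of Gaiotto--Moore--Neitzke \cite{GMN13}:
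\begin{equation}\label{family}
\nabla_t=D+t\varphi+t^{-1}\varphi^\dagger,\qquad t\to+\infty .
\end{equation}
Let $\rho_t(m)$ be its monodromy. Families $\nabla_0+t\varphi$ give the same answer (Remark \ref{other}).

For $\phi\in\A^\circ$, write $\pi:\Sigma\to X$ for the spectral cover and $\lambda$ for its tautological form. The class $[\re\lambda]$ lies in
\[
H=\ker\big(\pi_*:H^1(\Sigma,\rr)\to H^1(X,\rr)\big),
\]
which has the intersection form $p\cdot q=\int_\Sigma p\wedge q$. The map $\phi\mapsto[\re\lambda]$ gives local coordinates on $\A^\circ$, the \emph{real period coordinates}.

\begin{theorem}\label{exponent}
For every $Y$ there is a unique plurisubharmonic function $\nu_Y:\A\to[0,\infty)$ such that
\[
\frac1t\,N_Y\circ\rho_t\ \longrightarrow\ \nu_Y\circ\Char\qquad\text{in }L^1_{loc}(M^\circ)\text{ as }t\to\infty .
\]
It satisfies $\nu_Y(s\phi)=s\,\nu_Y(\phi)$ for $s>0$. On $\A^\circ$ it is continuous and convex in the real period coordinates. The function $u=\frac12\nu_Y^2$ satisfies there, in the sense of distributions,
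\begin{equation}\label{hessian}
\partial_p^2u+\partial_q^2u\ \geq\ 2\,|p\cdot q|\qquad\text{for all }p,q\in H .
\end{equation}
\end{theorem}

We call $\nu_Y$ the \emph{energy exponent}. The point of \eqref{hessian} is that its right side does not depend on $Y$.

\begin{definition}
A \emph{straight segment} is a path $(\phi^s)_{0\leq s\leq1}$ in $\A^\circ$ whose real period class, after Gauss--Manin transport, has the form $(1-s)p+sq$.
\end{definition}

Here is the main result.

\begin{theorem}[Length--area inequality]\label{main}
We have $\nu_X(\phi)=\|\phi\|$ for all $\phi\in\A$. For every $Y$ the following hold.
\begin{itemize}
\item[\rm(a)] For a straight segment with end classes $p$ and $q$,
\[
\nu_Y(\phi^0)\,\nu_Y(\phi^1)\ \geq\ |p\cdot q| .
\]
\item[\rm(b)] For every $\phi\in\A$ and $z,w\in\cc^*$ we have $\nu_Y(z\phi)\,\nu_Y(w\phi)\geq|\im(\bar zw)|\,\|\phi\|^2$. In particular
\[
\nu_Y(\phi)\,\nu_Y(i\phi)\ \geq\ \|\phi\|^2,
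\]
with equality for $Y=X$.
\item[\rm(c)] For every $\phi\in\A$, every $d\geq4$ and $\zeta=e^{2\pi i/d}$,
\[
\frac1d\sum_{k=1}^d\nu_Y(\zeta^k\phi)^2\ \geq\ \|\phi\|^2 .
\]
\end{itemize}
\end{theorem}

The inequality can also be written in the manner of Reich and Strebel. Let $\mu$ be the Beltrami coefficient of $Y$ with respect to $X$, and write $\phi_j=f_j\,dz$ locally. Put
\[
\|\phi\|_Y^2=\int\sum_j|\re\phi_j|_Y^2=\int_X\sum_j\frac{|\overline{f_j}-\mu f_j|^2}{1-|\mu|^2}\,dx\,dy .
\]

\begin{corollary}\label{RS}
For every nonzero $\phi\in\A$ and every $Y$,
\[
\frac{\|\phi\|^2}{\|i\phi\|_Y}\ \leq\ \nu_Y(\phi)\ \leq\ \|\phi\|_Y .
\]
In particular $\nu_Y(\phi)^2=\|\phi\|^2-2\re\int_X\mu\sum_jf_j^2\,dx\,dy+O(\|\mu\|_\infty^2)$ as $\mu\to0$.
\end{corollary}

The last statement is the analogue of Gardiner's variational formula \cite{Gar84}.

\subsection{Surfaces of least area in buildings}

A Lipschitz equivariant map $f$ from $\widetilde X$ to a CAT(0) space has a pullback tensor $g_f$ on $X$. It therefore has a Dirichlet integral $E_Y(f)=\int\tr_Yg_f$ and an area $\Area(f)=\int\sqrt{\det g_f}$. Following \cite{KNPS15}, a \emph{harmonic $\phi$-map} is an equivariant harmonic map to a building whose differential, on any open set mapped into one apartment, is $(\re\phi_1,\dots,\re\phi_r)$ up to order.

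\begin{theorem}\label{buildings}
For every $\phi\in\A$ there is a building $\B_\phi$ with an isometric action of $\Gamma$, and a harmonic $\phi$-map $h_\phi:\widetilde X\to\B_\phi$ with pullback tensor $\sum_j(\re\phi_j)^2$, such that
\[
E_Y(f)\ \geq\ \nu_Y(\phi)^2
\]
for every $Y$ and every equivariant Lipschitz map $f:\widetilde X\to\B_\phi$. The building is an asymptotic cone of $\SL_r\cc/\SU_r$, and the action is a limit of representations $\rho_t(m)$ with $t\to\infty$ and $\Char(m)\to\phi$.
\end{theorem}

\begin{corollary}\label{least}
Let $\phi\in\A$ be arbitrary.
\begin{itemize}
\item[\rm(a)] The map $(h_\phi,h_{i\phi}):\widetilde X\to\B_\phi\times\B_{i\phi}$ has least area among all equivariant Lipschitz maps. Its area is $\|\phi\|^2$.
\item[\rm(b)] If $e^{2\pi i/d}\phi=\phi$ in $\A$ for some $d\geq4$, then $h_\phi$ itself has least area among all equivariant Lipschitz maps to $\B_\phi$.
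\end{itemize}
\end{corollary}

Part (b) applies, for instance, to the curves $\lambda^{r-d}(\lambda^d-q_d)=0$ with $4\leq d\leq r$. For $r=2$, the map $h_\phi$ factors through the tree of leaves by a $1$-Lipschitz map. Theorems \ref{main} and \ref{buildings} then give \eqref{minsky} back.

\begin{caveat}
Theorem \ref{buildings} concerns buildings obtained from generic WKB limits. We do not claim the inequality for every harmonic $\phi$-map. It does pass to any CAT(0) space with an equivariant $1$-Lipschitz map to $\B_\phi$, such as an equivariant folding map from a universal building in the sense of \cite{KNPS15}. We also do not prove that $X$ is the only minimizer.
\end{caveat}

\subsection{Earlier work, and the idea of the proof}

Limits of representations as actions on buildings come from Kleiner--Leeb \cite{KL97} and Parreau \cite{Par12}. The local WKB estimate for Hitchin's equation conjectured in \cite{KNPS15} was proved by Mochizuki \cite{Moc16}, and extended to all Higgs bundles by Sagman--Smillie \cite{SS25}. Loftin--Tamburelli--Wolf \cite{LTW22} describe the limit maps for cubic differentials on the Hitchin section. Huang and Su \cite{HS26a,HS26b} have recently proved the geometric $P=W$ conjecture of \cite{KNPS15}. Along the way they obtain growth rates of regular functions on Hitchin fibers near cyclic directions, and they use convexity of a limiting energy in period coordinates. Those results are the closest to the existence and convexity statements of Theorem \ref{exponent}. To our knowledge, the lower bound \eqref{hessian} for a second complex structure is new, and so is Theorem \ref{main} for $r\geq3$.

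Corollary \ref{least} is not a formal consequence of nonpositive curvature. Conformal harmonic maps to products of several trees, and to symmetric spaces of rank at least three, can be unstable \cite{MSS22,SS22}. The positive results we know of concern products of two trees \cite{Wen07,SSa26} and groups of real rank two \cite{Lab17}.

\begin{outline} The proof has three steps.
\begin{itemize}
\item[\emph{Step 1.}] For every $Y$, the function $\frac12N_Y^2$ is a K\"ahler potential on $M_B$, by a theorem of Hitchin. The corresponding metric dominates the Goldman form, which is topological. This is a pointwise inequality of Wirtinger type, of the kind used in hyperk\"ahler geometry by Verbitsky \cite{Ver95}.
\item[\emph{Step 2.}] The spectral curves over $X$ give approximate holomorphic coordinates near infinity in $M_B$, in which the Goldman form becomes the intersection form. They are the first two terms of the WKB coordinates of \cite{GMN13}, and we construct them directly. Step 1 then passes to the limit and gives \eqref{hessian}.
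\item[\emph{Step 3.}] Along a straight segment, \eqref{hessian} and homogeneity give the differential inequality $\nu_Y''\geq(p\cdot q)^2/\nu_Y^3$. Integrating it gives Theorem \ref{main}.
\end{itemize}
\end{outline}

\subsection{Plan of the paper and conventions}

Section \ref{metric} contains Step 1 and the facts about asymptotic cones that we need. Section \ref{spectral} collects the geometry of the Hitchin system. Step 2 and the proof of Theorem \ref{exponent} are in Section \ref{perturbation}. Step 3 and the remaining proofs are in Section \ref{inequality}.

\begin{itemize}
\item[--] We put $n=\dim_\cc\A$, so that $\dim_\rr H=\dim_\cc M_B=2n$, and we write $\eps=1/t$.
\item[--] Hermitian metrics have determinant one. A metric $K$ on a flat bundle induces, at each point of $\widetilde X$, a metric on the dual of the space of flat sections. This is an equivariant map $h_K:\widetilde X\to\SL_r\cc/\SU_r$. We normalize distances so that its differential is $\Psi_K$.
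\item[--] On a complex manifold with complex structure $J$ we put $d^cf=-df\circ J$. The Levi form is $\cL_f(A,B)=dd^cf(A,JB)$. Thus $\cL_f(A,A)$ is the Laplacian of $f$ along a holomorphic disc with velocity $A$.
\item[--] The letters $c$ and $C$ in estimates denote positive constants which may change from line to line.
\end{itemize}

\section{Energy and Area}\label{metric}

\subsection{The energy as a K\"ahler potential}

The irreducible representations form a complex manifold $M_B^s\subset M_B$, with tangent spaces $H^1(X,\mathrm{ad}\,\rho)$. It carries Goldman's holomorphic symplectic form \cite{Gol84}
\[
\Omega(A,B)=\int_X\tr(A\wedge B).
\]
Neither structure depends on a complex structure on the surface.

Fix $Y$. For $\rho\in M_B^s$, the infimum defining $N_Y(\rho)$ is attained at a unique harmonic metric, which depends smoothly on $\rho$ \cite{Cor88}. Represent tangent vectors by $1$-forms that are harmonic for $Y$ and this metric, and let $\|A\|$ be the $L^2$ norm. Hitchin showed that $e=\frac12N_Y^2$ is a K\"ahler potential for this norm \cite[\S9]{Hit87a}:
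\begin{equation}\label{potential}
\cL_e(A,A)=\|A\|^2 .
\end{equation}
The argument is the same in every rank, and we recall it to fix the constant. Along a holomorphic family $\nabla+sA+s^2A_2+\cdots$ with $A$ harmonic, the harmonic metric is constant to first order. It is a critical point of the energy, so $e$ can be computed to second order with the metric fixed. The term $A_2$ contributes a harmonic function of $s$. The Laplacian at $s=0$ is therefore the sum of the squared norms of the hermitian parts of $A$ and $iA$, which is $\|A\|^2$.

\begin{proposition}\label{wirtinger}
On $M_B^s$ we have
\[
\cL_e(A,A)+\cL_e(B,B)\ \geq\ 2\,|\Omega(A,B)| .
\]
Moreover the function $F_Y=(1+N_Y^2)^{1/2}$ is plurisubharmonic.
\end{proposition}

\begin{proof}
The Cauchy--Schwarz inequality gives $|\Omega(A,B)|\leq\|A\|\,\|B\|$, and the first statement follows from \eqref{potential}. The first variation of $e$ is $de(A)=\re\langle\Psi,A\rangle$, where $\|\Psi\|=N_Y$. Hence $de(A)^2+de(JA)^2\leq N_Y^2\|A\|^2$. Since $F_Y=(1+2e)^{1/2}$,
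\[
\cL_{F_Y}(A,A)=\frac{\|A\|^2}{F_Y}-\frac{de(A)^2+de(JA)^2}{F_Y^3}\ \geq\ 0 .\qedhere
\]
\end{proof}

If the identity map from $Y$ to $Y'$ is $Q$-quasiconformal, then
\begin{equation}\label{qc}
N_{Y}^2\leq Q\,N_{Y'}^2 .
\end{equation}

\subsection{Maps to asymptotic cones}

Let $f$ be a Lipschitz map from a plane domain to a CAT(0) space. By Kirchheim's theorem \cite{Kir94} and the parallelogram identity of Korevaar--Schoen \cite[\S2.3]{KS93}, at almost every point $P$ there is a nonnegative quadratic form $g_f$ such that
\begin{equation}\label{kirchheim}
d\big(f(P'),f(P'')\big)=g_f(P'-P'')^{1/2}+o\big(|P'-P|+|P''-P|\big).
\end{equation}
This is the pullback tensor.

\begin{lemma}\label{area}
For an equivariant Lipschitz map $f$ from $\widetilde X$ to a CAT(0) space, $\Area(f)=\frac12\inf_YE_Y(f)$.
\end{lemma}

\begin{proof}
The inequality $\leq$ is that of the arithmetic and geometric means. Conversely, fix a smooth metric $g_0$ and $\delta>0$. Choose smooth metrics $g_k\geq\delta g_0$ converging boundedly and almost everywhere to $g=g_f+\delta g_0$. For their conformal structures $Y_k$, dominated convergence gives $\lim\frac12E_{Y_k}(f)=\frac12\int\tr_gg_f\,\dv_g\leq\int\dv_g$. Now let $\delta\to0$.
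\end{proof}

Suppose we are given representations $\rho_l$, numbers $t_l\to\infty$, and equivariant maps $h_l:\widetilde X\to\SL_r\cc/\SU_r$ which are $Ct_l$-Lipschitz. Fix a non-principal ultrafilter $\omega$ and a point $P_0\in\widetilde X$. The asymptotic cone $\Cone_\omega$, with scale factors $t_l$ and base points $h_l(P_0)$, is a complete affine building \cite{KL97}. The group $\Gamma$ acts on it, and the $h_l$ define an equivariant Lipschitz map $h_\omega$. The vector valued distance in $\Cone_\omega$ is the $\omega$-limit of the rescaled vector valued distances \cite{Par12}.

\begin{lemma}\label{lift}
Every equivariant Lipschitz map $f:\widetilde X\to\Cone_\omega$ satisfies
\[
E_Y(f)\ \geq\ \lim_\omega\,t_l^{-2}N_Y(\rho_l)^2 .
\]
\end{lemma}

\begin{proof}
Take a smooth triangulation of $X$, with affine coordinates on each triangle, and cut each triangle into $k^2$ similar ones. On each small triangle, let $q_k$ be the constant quadratic form for which the edge lengths are the distances between the $f$-images of the vertices. The forms $q_k$ are nonnegative and uniformly bounded. By \eqref{kirchheim} they converge almost everywhere to $g_f$.

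Fix $k$. For one vertex in each $\Gamma$-orbit, represent its image under $f$ by a sequence in the symmetric space, and extend by $\rho_l$-equivariance. This gives forms $q_{k,l}$ with $\lim_\omega t_l^{-2}q_{k,l}=q_k$. By Reshetnyak's theorem \cite{Res68}, a geodesic triangle in a CAT(0) space is filled by a $1$-Lipschitz map from its Euclidean comparison triangle, which is isometric on each side. Filling the triangles equivariantly, we obtain a $\rho_l$-equivariant Lipschitz map whose pullback tensor is at most $q_{k,l}$. Therefore
\[
\lim_\omega t_l^{-2}N_Y(\rho_l)^2\leq\int\tr_Yq_k .
\]
Let $k\to\infty$.
\end{proof}

\section{Spectral Covers and Periods}\label{spectral}

In this section, types of forms and the operators $\partial,\bar\partial$ refer to the complex structure of $M^\circ\subset M_{Dol}$.

\subsection{The WKB family}

Points of $M^\circ$ are stable Higgs bundles, so the representations $\rho_t(m)$ are irreducible \cite{Sim92,Sim97}. Let $(a,\dot\varphi)$ be a tangent vector to the space of solutions $(D,\varphi)$ of Hitchin's equation. It varies \eqref{family} by $a+t\dot\varphi+t^{-1}\dot\varphi^\dagger$. Substituting this in $\Omega$ gives
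\begin{equation}\label{twistor}
\sigma_\eps:=\eps\,\rho_t^*\Omega=\sigma+\eps\kappa-\eps^2\bar\sigma,
\end{equation}
where
\[
\sigma=\int_X\tr(a\wedge\dot\varphi'+\dot\varphi\wedge a'),\qquad
\kappa=\int_X\tr(a\wedge a'+\dot\varphi\wedge\dot\varphi'^\dagger+\dot\varphi^\dagger\wedge\dot\varphi').
\]
Here $\sigma$ is the holomorphic symplectic form of $M_{Dol}$, and $\kappa$ is a closed real $(1,1)$-form.

Write $sm=(\cE,s\varphi)$. Changing $t$ is almost the same as scaling the Higgs field.

\begin{lemma}\label{rescale}
Let $s$ range over a compact interval in $(0,\infty)$, and $m$ over a relatively compact open subset of $M^\circ$. For small $\eps\geq0$ there are points $S_{s,\eps}(m)\in M^\circ$, depending smoothly on $(s,\eps,m)$, such that
\[
S_{s,0}(m)=sm,\qquad \rho_{st}(m)=\rho_t\big(S_{s,1/t}(m)\big).
\]
\end{lemma}

\begin{proof}
Let $M_{Hod}\to\cc$ be the moduli space of stable $\eps$-connections \cite{Sim97}. It is smooth over $\cc$, and its fiber over $0$ is the stable locus of $M_{Dol}$. The holomorphic structure $D''+\eps\varphi^\dagger$ and the $\eps$-connection $\eps D'+\varphi$ define a point $\Theta(m,\eps)\in M_{Hod}$. The map $\Theta$ is smooth, commutes with the projections to $\cc$, and is the identity for $\eps=0$. So it is a diffeomorphism near any compact subset of $M^\circ\times\{0\}$.

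Multiplying an $\eps$-connection by $s$ gives an $s\eps$-connection. This action on $M_{Hod}$ preserves the monodromy for $\eps\neq0$, and is $m\mapsto sm$ for $\eps=0$. Define $S$ by $\Theta(S_{s,\eps}(m),\eps)=s\cdot\Theta(m,\eps/s)$.
\end{proof}

\subsection{Action variables}

We use the standard description of the Hitchin system \cite{Hit87b,BNR89}; see also \cite[\S3]{Fre99}. The map $M^\circ\to\A^\circ$ is a holomorphic Lagrangian fibration for $\sigma$. Its fiber over $\phi$ consists of direct images $\pi_*L$ of line bundles on $\Sigma$. It is a torsor under the Prym variety $H/\Lambda$, where $\Lambda=H\cap2\pi H^1(\Sigma,\zz)$. The class of a harmonic form $e\in H$ acts by tensoring $L$ with the flat line bundle $d+ie$.

Over a simply connected open set $U\subset\A^\circ$, choose a basis $e_1,\dots,e_{2n}$ of $\Lambda$, and put $M_U=\Char^{-1}(U)$. The torus $T=\rr^{2n}/\zz^{2n}$ then acts on $M_U$ by biholomorphisms, simply transitively on the fibers. Its generators are
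\[
R_j=V_j+\overline{V_j},
\]
where the $V_j$ are commuting holomorphic vector fields. The forms $\iota_{V_j}\sigma$ are pulled back from closed holomorphic $1$-forms on $U$, which are a real basis of the holomorphic cotangent space at each point.

Let $\xi$ be the vector field generating $m\mapsto sm$. This flow preserves the $R_j$ and multiplies $\sigma$ by $s$. By Cartan's formula,
\[
\iota_{V_j}\sigma=da_j,\qquad a_j=\sigma(R_j,\xi).
\]
To compute $a_j$, represent the Dolbeault class of $ie_j^{0,1}$ by a form $b$ which vanishes over a neighborhood of the branch points. Then $R_j$ changes the holomorphic structure of $\pi_*L$ by the diagonal matrix of the values of $b$ on the sheets. Thus $a_j=\int_\Sigma b\wedge\lambda=i\int_\Sigma e_j\wedge\lambda$, and
\[
y_j:=\im a_j=e_j\cdot[\re\lambda].
\]
So $y=(y_1,\dots,y_{2n})$ are the real period coordinates, once we identify $H$ with $\rr^{2n}$ by $p\mapsto(e_j\cdot p)_j$. They are homogeneous of degree one. From now on we choose $U$ invariant under positive scaling, and such that $y$ identifies it with an open convex cone. Such sets cover $\A^\circ$.

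\subsection{The Goldman form on a Hitchin fiber}

Let $\kappa_0$ be the average of $\kappa$ under $T$. It is an invariant closed real $(1,1)$-form. Hence the real $1$-forms
\[
\eta_j=\iota_{R_j}\kappa_0
\]
are closed and invariant. Put $P_{jk}=\eta_j(R_k)=\kappa_0(R_j,R_k)$. The next lemma determines the constant in Theorem \ref{main}.

\begin{lemma}\label{class}
We have $P_{jk}=-e_j\cdot e_k$. In particular $P$ is constant and invertible, and $p^{\mathsf T}P^{-1}q=p\cdot q$ for $p,q\in H=\rr^{2n}$.
\end{lemma}

\begin{proof}
Consider any family of flat connections on a closed surface $S$, parametrized by a torus $T^2$ with coordinates $s,s'$, and carried by a bundle $\mathcal F$ on $S\times T^2$. Extend it to a connection on $\mathcal F$. Its curvature has the form $ds\wedge A+ds'\wedge B+C\,ds\wedge ds'$, where $A$ and $B$ represent the derivatives of the family. By Chern--Weil theory,
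\begin{equation}\label{chernweil}
4\pi^2\int_{S\times T^2}\ch_2(\mathcal F)=\int_{T^2}\Big(\int_S\tr(A\wedge B)\Big)ds\,ds' .
\end{equation}

Take for $T^2$ the orbit of a point $\pi_*L_0$ under $R_j$ and $R_k$, with $j\neq k$. Let $\cP$ be the Poincar\'e bundle on the product of $\Sigma$ with its Prym variety, trivialized along one point of $\Sigma$. The class $c_1(\cP)$ has only a mixed K\"unneth component. Its product with any class from $H^2(\Sigma)$ is therefore zero. The Grothendieck--Riemann--Roch theorem, restricted to $T^2$, now gives
\[
\int_{X\times T^2}\ch_2\big(\pi_*(L_0\otimes\cP)\big)=\int_{\Sigma\times T^2}\ch_2(\cP).
\]
The bundle on the left carries the flat connections \eqref{family}. The one on the right carries the flat connections $d+ise_j+is'e_k$. By \eqref{chernweil},
\[
\int_{T^2}\rho_t^*\Omega=\int_\Sigma ie_j\wedge ie_k=-e_j\cdot e_k .
\]
The form $\sigma$ vanishes on the fiber, and $\kappa$ is cohomologous to $\kappa_0$. So the left side equals $P_{jk}$, by \eqref{twistor}.

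Finally, if $p=\sum c_ke_k$ and $q=\sum c'_ke_k$, their coordinate vectors are $-Pc$ and $-Pc'$. Hence $p^{\mathsf T}P^{-1}q=-c^{\mathsf T}Pc'=p\cdot q$.
\end{proof}

\begin{lemma}\label{corrector}
There is a smooth real function $\vartheta$ on $M_U$ such that the functions $b_j=iV_j\vartheta$ satisfy
\[
\iota_{V_j}\kappa=(\eta_j+db_j)^{0,1}.
\]
\end{lemma}

\begin{proof}
On each fiber, $\kappa-\kappa_0$ is an exact real $(1,1)$-form. It equals $i\partial\bar\partial\vartheta$ there, for a unique $\vartheta$ of mean zero, and $\vartheta$ is smooth on $M_U$. The closed $(1,1)$-form $\kappa_1=\kappa-\kappa_0-i\partial\bar\partial\vartheta$ vanishes on the fibers and has $T$-average zero.

The form $\iota_{V_j}\kappa_1$ is $\bar\partial$-closed of type $(0,1)$, and vanishes on the fibers. Write it as $\sum f_k\,d\bar w_k$, in holomorphic coordinates $w_k$ on the base. The $f_k$ are holomorphic along the compact connected fibers, hence constant along them. They have average zero, so they vanish. It remains to note that $\iota_{V_j}\kappa_0=\eta_j^{0,1}$ and $\iota_{V_j}\partial\bar\partial\vartheta=\bar\partial(V_j\vartheta)$.
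\end{proof}

\subsection{An upper bound for the energy}

Fix a conformal metric on $X$, to measure tangent vectors.

\begin{lemma}\label{normal}
Let $m=(\cE,\varphi)\in M^\circ$, $\phi=\Char(m)$ and $\delta>0$. There is a smooth hermitian metric $K$ on $\cE$ with the following property. For all large $t$ and all unit tangent vectors $v$, the ordered eigenvalues of $t^{-1}\Psi_K(v)$ for the connection $\nabla_t$ are within $\delta$ of the ordered numbers $\re\phi_j(v)$. Consequently
\[
\limsup_{t\to\infty}\,t^{-1}N_Y(\rho_t(m))\leq\|\phi\|_Y .
\]
\end{lemma}

\begin{proof}
At a point $x\in X$, the function $K\mapsto|\varphi_x|_K^2$ is geodesically convex on the space of metrics on $\cE_x$, and its infimum is $\sum_j|\phi_j|^2$. Fix a metric $K_0$, and for $\delta'>0$ minimize $|\varphi_x|_K^2+\delta'd(K,K_0)^2$. This function is proper and has positive definite Hessian, so its minimizer is unique and smooth in $x$. As $\delta'\downarrow0$, the minimum decreases to the continuous function $\sum_j|\phi_j|^2$, and it does so uniformly by Dini's theorem.

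For small $\delta'$ we thus get a metric $K$ with $|\varphi|_K^2-\sum_j|\phi_j|^2$ uniformly small. In a $K$-unitary basis in which $\varphi_x$ is triangular, this difference is the squared norm of the off-diagonal part. So the eigenvalues of the hermitian part of $\varphi(v)$ are uniformly close to the $\re\phi_j(v)$. For this fixed $K$, the matrix $t^{-1}\Psi_K(v)$ converges uniformly to that hermitian part.
\end{proof}

\section{Singular Perturbation of the Complex Structure}\label{perturbation}

All estimates in this section hold on a given compact subset of $M_U$, for small $\eps$. There $\re\sigma_\eps$ is nondegenerate, so $\rho_t$ is a local diffeomorphism to $M_B^s$. Let $J_\eps$ be the complex structure pulled back from $M_B^s$. For $J_\eps$ the form $\sigma_\eps$ has type $(2,0)$.

\subsection{WKB coordinates to first order}

Consider the closed complex $1$-forms
\[
\alpha_j=da_j+\eps(\eta_j+db_j),\qquad j=1,\dots,2n .
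\]
Their imaginary parts are exact:
\[
\im\alpha_j=dv_j,\qquad v_j=y_j+\eps\im b_j .
\]
Fix a Riemannian metric $|\cdot|$ on $M_U$, and put $|W|_\eps^2=\sum_j|\alpha_j(W)|^2$. Define measures
\[
\dv=\Big|\bigwedge_jdy_j\wedge\bigwedge_j\eta_j\Big|,\qquad
\dv_\eps=\eps^{-2n}\Big|\bigwedge_j\im\alpha_j\wedge\bigwedge_j\re\alpha_j\Big| .
\]
Since $P$ is constant, $\dv$ is a constant multiple of Lebesgue measure in $y$ times Haar measure on the fibers.

\begin{proposition}\label{coordinates}
The following hold for small $\eps$.
\begin{itemize}
\item[\rm(i)] For real tangent vectors, $c\,\eps|W|\leq|W|_\eps\leq C(|dy(W)|+\eps|W|)$. In particular the forms $\re\alpha_j$, $\im\alpha_j$ are a coframe.
\item[\rm(ii)] $\dv_\eps=(1+O(\eps))\,\dv$.
\item[\rm(iii)] Let $J^0_\eps$ be the complex structure for which the $\alpha_j$ have type $(1,0)$. Then $|J_\eps-J_\eps^0|_\eps=O(\eps)$.
\item[\rm(iv)] For $p\in\rr^{2n}$, let $Z_p$ be the real vector field with $\alpha_j(Z_p)=ip_j$ for all $j$. Then
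\[
\eps^2\rho_t^*\Omega(Z_p,Z_q)=p\cdot q+O(\eps).
\]
\end{itemize}
\end{proposition}

\begin{proof}
Over a point of $U$, let
\[
\mathcal K=\Big\{c\in\cc^{2n}:\sum c_j\,da_j=0\Big\}=\Big\{c\in\cc^{2n}:\sum c_jV_j=0\Big\}.
\]
These spaces form a vector bundle of rank $n$ over $U$. Since the $da_j$ are independent over $\rr$, we have $\mathcal K\oplus\overline{\mathcal K}=\cc^{2n}$. For $c\in\mathcal K$, the function $\sum c_jb_j=i\sum c_jV_j\vartheta$ vanishes on the whole fiber. So at the points of that fiber
\begin{equation}\label{kernel}
\eps^{-1}\sum c_j\alpha_j=\sum c_j(\eta_j+db_j),
\end{equation}
and this form agrees with $\sum c_j\eta_j$ on vertical vectors.

(i) The upper bound is clear. If the lower bound fails, there are $\eps_l\to0$ and unit vectors $W_l\to W$ with $|W_l|_{\eps_l}=o(\eps_l)$. Then $da_j(W)=0$ for all $j$, so $W$ is vertical. Apply \eqref{kernel} to $W_l$, using a local section of $\mathcal K$, and pass to the limit. We get $\sum c_j\eta_j(W)=0$ for all $c\in\mathcal K$. The $\eta_j(W)$ are real, so the same holds for $c\in\overline{\mathcal K}$, and they all vanish. Since $P$ is invertible, $W=0$, a contradiction.

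(ii) At a given point, choose a basis of $\cc^{2n}$ whose last $n$ vectors span $\mathcal K$, and form the corresponding combinations of the $\alpha_j$. The first $n$ are a basis of the $(1,0)$-forms of the base, up to $O(\eps)$. The last $n$ are $\eps$ times the forms \eqref{kernel}. Thus $\bigwedge\alpha_j\wedge\bigwedge\bar\alpha_j$ is a polynomial in $\eps$ divisible by $\eps^{2n}$. Its coefficient of $\eps^{2n}$ involves the forms \eqref{kernel} only through their vertical parts, so it is unchanged if the $b_j$ are replaced by zero. After that replacement, $\dv_\eps=\dv$ exactly.

(iii) Let $V_j'$ be the vector field of type $(1,0)$ on $M_U$ with $\iota_{V'_j}\sigma=(\eta_j+db_j)^{1,0}$. Put $W_j=V_j+\eps V_j'$. By \eqref{twistor} and Lemma \ref{corrector},
\[
\beta_j:=\iota_{W_j}\sigma_\eps=\alpha_j+\eps^2\,\iota_{V_j'}\kappa .
\]
The $\beta_j$ have type $(1,0)$ for $J_\eps$, and $|\beta_j-\alpha_j|_\eps=O(\eps)$ by (i). So they are a basis of the $(1,0)$-forms of $J_\eps$, and (iii) follows.

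(iv) Put $Q_{jk}=\sigma_\eps(W_j,W_k)=\beta_j(W_k)$. We have $da_j(V_k)=0$, and
\[
da_j(V_k')=\sigma(V_j,V'_k)=-(\eta_k+db_k)(V_j).
\]
Also $V_kb_j=V_jb_k$, because the $V_j$ commute. Therefore
\[
Q_{jk}=\eps\big(\eta_j(V_k)-\eta_k(V_j)\big)+O(\eps^2).
\]
The expression in parentheses is $\kappa_0(\overline{V_j},V_k)+\kappa_0(V_j,\overline{V_k})=P_{jk}$.

Since $\sigma_\eps$ has type $(2,0)$, we can write $\sigma_\eps(A,B)=\beta(A)^{\mathsf T}Q'\beta(B)$ for some matrix $Q'$. Evaluating on the $W_j$ gives $Q=Q^{\mathsf T}Q'Q$, so $Q'=-Q^{-1}$ and $\eps Q'=-P^{-1}+O(\eps)$. As $\beta(Z_p)=ip+O(\eps)$, we obtain
\[
\eps^2\rho_t^*\Omega(Z_p,Z_q)=\eps\,\sigma_\eps(Z_p,Z_q)=p^{\mathsf T}P^{-1}q+O(\eps).
\]
Now apply Lemma \ref{class}.
\end{proof}

\subsection{Limits of plurisubharmonic functions}

A plurisubharmonic function on $(\cc^*)^{2n}$, averaged over the compact tori, is a convex function of the logarithms of the absolute values. The next lemma is an approximate version of this fact. Write $Z_j$ for the fields $Z_p$ attached to the standard basis of $\rr^{2n}$, and $\partial_j=\partial/\partial y_j$.

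\begin{lemma}\label{weak}
Let $f_\eps\geq0$ be smooth $J_\eps$-plurisubharmonic functions, uniformly bounded on compact subsets of $M_U$.
\begin{itemize}
\item[\rm(i)] Every sequence $\eps\to0$ has a subsequence along which $f_\eps$ converges in $L^1_{loc}$ to a function of $y$ alone.
\item[\rm(ii)] Let $(\chi_{jk})$ be a symmetric matrix of smooth compactly supported functions on $U$. Then
\[
\int f_\eps\sum_{j,k}(\partial_j\partial_k\chi_{jk})(y)\,\dv=\int\sum_{j,k}\chi_{jk}(v)\,\cL_{f_\eps}(Z_j,Z_k)\,\dv_\eps+O(\eps).
\]
The error is uniform when the $\chi_{jk}$ have fixed compact support and are bounded in $C^3$.
\end{itemize}
\end{lemma}

Here $v=(v_j)$, and the integrals are taken over the preimage of a fixed compact neighborhood of the support. Since $v=y+O(\eps)$, the integrands vanish near its boundary.

\begin{proof}
Put $Z_j'=J_\eps^0Z_j$. Up to sign, the fields $Z_j,Z_j'$ are dual to a coframe of closed forms. So they commute and preserve $\dv_\eps$. Moreover $Z_jv_k=\delta_{jk}$ and $Z_j'v_k=0$.

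Let $f$ be any smooth $J_\eps$-plurisubharmonic function, and put $\tau_f=\sum_j\cL_f(Z_j,Z_j)$. By Proposition \ref{coordinates}(iii), the fields $Z_j,J_\eps Z_j$ are an almost orthonormal frame for $|\cdot|_\eps$. The form $\cL_f$ is nonnegative and $J_\eps$-invariant, so $|dd^cf|_\eps\leq C\tau_f$. Hence
\begin{equation}\label{first}
dd^cf(Z_j,Z'_k)=\cL_f(Z_j,Z_k)+O(\eps)\,\tau_f .
\end{equation}
On the other hand $dd^cf(Z_j,Z_k')=Z_j(d^cf(Z_k'))-Z_k'(d^cf(Z_j))$. Multiply by a test function $\chi(v)$ and integrate by parts. The second term disappears, and
\begin{equation}\label{second}
\int\chi\,dd^cf(Z_j,Z_k')\,\dv_\eps=-\int\partial_j\chi\;d^cf(Z_k')\,\dv_\eps .
\end{equation}
Finally, Proposition \ref{coordinates}(iii) gives
\begin{equation}\label{third}
d^cf(Z_k')=-df(J_\eps J^0_\eps Z_k)=Z_kf+O(\eps)\,|df|_\eps .
\end{equation}

Take $\chi\geq0$, apply these formulas to $\chi^2$ with $j=k$, and sum over $j$. For small $\eps$ the error in \eqref{first} is absorbed, and we get
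\begin{equation}\label{caccioppoli}
\int\chi^2\tau_f\,\dv_\eps\leq C\int\chi\,|df|_\eps\,\dv_\eps .
\end{equation}
The function $f_\eps^2$ is also plurisubharmonic. It satisfies $\tau_{f_\eps^2}\geq c|df_\eps|_\eps^2$ and $|d(f_\eps^2)|_\eps\leq C|df_\eps|_\eps$. Applying \eqref{caccioppoli} to it, and using the Cauchy--Schwarz inequality, we bound $\int\chi^2|df_\eps|^2_\eps\,\dv_\eps$. Then we apply \eqref{caccioppoli} to $f_\eps$ itself. Altogether,
\begin{equation}\label{bounds}
\int\big(|df_\eps|_\eps^2+\tau_{f_\eps}\big)\,\dv_\eps\leq C\qquad\text{on compact sets.}
\end{equation}

By Proposition \ref{coordinates}(i) and (ii), the $f_\eps$ are therefore locally bounded in $W^{1,2}$ for the fixed metric, and $R_jf_\eps=O(\eps)$ in $L^2_{loc}$. Rellich's theorem gives (i).

For (ii), use \eqref{first}--\eqref{third} with $\chi=\chi_{jk}$, and integrate by parts once more in the term containing $Z_kf_\eps$. The errors are $O(\eps)$ by \eqref{bounds}. This gives the formula with $v$ and $\dv_\eps$ on the left. Replacing them by $y$ and $\dv$ costs $O(\eps)$, since $f_\eps$ is bounded.
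\end{proof}

\subsection{Existence of the energy exponent}

We need an elementary fact about almost convex functions.

\begin{lemma}\label{slopes}
Let $g(t)=O(t)$ as $t\to\infty$. Suppose that for all large $t$, the restriction of $g$ to $[t,8t]$ is within a fixed distance of a convex function. Then $g(t)/t$ converges.
\end{lemma}

\begin{proof}
The slopes $s_k=2^{-k}(g(2^{k+1})-g(2^k))$ are bounded and satisfy $s_k\geq s_{k-1}-C2^{-k}$. So they converge to a limit $s$, and $2^{-k}g(2^k)\to s$. Consider the convex approximation on $[2^{k-1},2^{k+2}]$. Its chords within $[2^k,2^{k+1}]$ have slopes between $s_{k-1}-o(1)$ and $s_{k+1}+o(1)$. Hence $g(t)=st+o(t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exponent}]
Put $f_\eps=\eps F_Y\circ\rho_t$. It differs from $\eps N_Y\circ\rho_t$ by at most $\eps$, and it is $J_\eps$-plurisubharmonic by Proposition \ref{wirtinger}. Using the metric that solves Hitchin's equation at $m$ as a competitor shows that $f_\eps$ is locally uniformly bounded. So Lemma \ref{weak} applies.

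\emph{Convergence and homogeneity.} Let $\chi\geq0$ be a test function on $U$. For $1\leq s\leq8$ put
\[
G(t,s)=\int F_Y(\rho_t(m))\,s^{-2n}\chi(y/s)\,\dv,\qquad g(t)=G(t,1).
\]
We have the identity
\[
\frac{\partial^2}{\partial s^2}\big(s^{-2n}\chi(y/s)\big)=\sum_{j,k}\partial_j\partial_k\big(s^{-2n-2}y_jy_k\,\chi(y/s)\big),
\]
and the matrix being differentiated on the right is nonnegative. By Lemma \ref{weak}(ii), $\partial_s^2G(t,s)\geq-Ct\eps=-C$. Thus $G(t,\cdot)$ is within a bounded distance of a convex function.

The map $m\mapsto sm$ multiplies $y$ by $s$ and $\dv$ by $s^{2n}$. The map $S_{s,\eps}$ of Lemma \ref{rescale} differs from it by $O(\eps)$ in $C^1$, and $F_Y\circ\rho_t=O(t)$. Changing variables by $S_{s,\eps}$ therefore gives
\begin{equation}\label{scaling}
g(st)=G(t,s)+O(1).
\end{equation}
By Lemma \ref{slopes}, the quantity $g(t)/t=\int f_\eps\,\chi(y)\,\dv$ converges. This holds for every $\chi$, so all the subsequential limits in Lemma \ref{weak}(i) coincide. Call the limit $\nu_Y$. Dividing \eqref{scaling} by $t$ and letting $t\to\infty$ shows that it is homogeneous of degree one.

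\emph{Convexity.} Take $\chi_{jk}=p_jp_k\chi$ in Lemma \ref{weak}(ii). In the limit, $\partial_p^2\nu_Y\geq0$ for all $p$. So $\nu_Y$ has a continuous convex representative on $U$, and these representatives agree on overlaps.

\emph{The inequality \eqref{hessian}.} The functions $u_\eps=\frac12\eps^2N_Y^2\circ\rho_t$ also satisfy the hypotheses of Lemma \ref{weak}, and they converge to $u=\frac12\nu_Y^2$. By Propositions \ref{wirtinger} and \ref{coordinates}(iv),
\[
\cL_{u_\eps}(Z_p,Z_p)+\cL_{u_\eps}(Z_q,Z_q)\ \geq\ 2\,|p\cdot q|-O(\eps).
\]
Apply Lemma \ref{weak}(ii) to $u_\eps$, with $\chi_{jk}=(p_jp_k+q_jq_k)\chi$, and let $\eps\to0$.

\emph{Singular spectral curves.} The $y_j$ are pluriharmonic, so $\nu_Y$ is plurisubharmonic on $\A^\circ$. By Lemma \ref{normal},
\begin{equation}\label{upper}
0\leq\nu_Y(\phi)\leq\|\phi\|_Y
\end{equation}
there. The complement of $\A^\circ$ is a proper algebraic subset, and $\nu_Y$ is locally bounded near it. Hence $\nu_Y$ has a unique plurisubharmonic extension to $\A$. The extension is homogeneous by uniqueness.
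\end{proof}

The following lemma lets us pass inequalities from $\A^\circ$ to $\A$. In particular it shows that \eqref{upper} holds everywhere.

\begin{lemma}\label{approach}
Given $\phi\in\A$ and countably many locally bounded plurisubharmonic functions $f$ on $\A$, there is a sequence $\phi^{(l)}\to\phi$ with $f(\phi^{(l)})\to f(\phi)$ for each of them. It can be chosen in any prescribed set of full measure.
\end{lemma}

\begin{proof}
As a ball shrinks to its center $\phi$, both the supremum and the mean of $f$ over it tend to $f(\phi)$. So the mean of $|f-f(\phi)|$ tends to zero. Choose $\phi^{(l)}$ within distance $1/l$ of $\phi$ so that the first $l$ functions are within $1/l$ of their values at $\phi$.
\end{proof}

\begin{remark}\label{other}
Suppose that holomorphic connections $\nabla_0$ on the bundles $\cE$ are given, depending smoothly on $m$ in an open subset of $M^\circ$. Then $\eps\nabla_0+\varphi$ is a smooth family of points of $M_{Hod}$. As in Lemma \ref{rescale}, the monodromy of $\nabla_0+t\varphi$ is $\rho_t$ composed with a map that tends to the identity in $C^1$. So this family has the same energy exponent.
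\end{remark}

\section{The Length--Area Inequality}\label{inequality}

\subsection{A comparison lemma in the plane}

The distance $\ell$ from the origin to a point in uniform motion satisfies Ermakov's equation $\ell''=c^2/\ell^3$, where $c$ is the angular momentum. We compare $\nu_Y$ with its solutions.

\begin{lemma}\label{plane}
Let $u\geq0$ be continuous and homogeneous of degree two on an open cone in $\rr^2$. Suppose that for some $c>0$,
\begin{equation}\label{star}
\partial_p^2u+\partial_q^2u\geq2c\,|\det(p,q)|\qquad\text{for all }p,q\in\rr^2
\end{equation}
in the sense of distributions. Let $I$ be a compact interval such that the cone contains $\{1\}\times I$. Put $\ell(s)=\sqrt{2u(1,s)}$, and let $\ell_0=\ell(s_0)$ be its minimum on $I$. Then $\ell_0>0$, and for $s,s'\in I$,
\begin{equation}\label{comparison}
\ell(s)^2\geq\ell_0^2+\frac{c^2(s-s_0)^2}{\ell_0^2},\qquad\quad \ell(s)\,\ell(s')\geq c\,|s-s'| .
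\end{equation}
\end{lemma}

\begin{proof}
Taking $p=q$ shows that $u$ is locally convex, so its Hessian is a nonnegative matrix valued measure. Its Lebesgue density satisfies \eqref{star} almost everywhere, first for rational $p,q$ and then for all. Choosing for $p,q$ suitable multiples of the eigenvectors shows that this density has determinant at least $c^2$.

Write $u(x,y)=\frac12x^2f(y/x)$, where $f=\ell^2$ is convex near $I$. With $s=y/x$,
\[
u_{xx}=f-sf'+\tfrac12s^2f'',\qquad u_{xy}=\tfrac12(f'-sf''),\qquad u_{yy}=\tfrac12f''.
\]
So the density of $f''$ satisfies $\frac12ff''-\frac14f'^2\geq c^2$ almost everywhere. In particular $1/f$ is locally integrable. Since $f$ is locally Lipschitz, it has no zeros. The singular part of $f''$ is nonnegative, so we obtain the inequality of measures
\begin{equation}\label{ermakov}
\ell''\geq c^2\ell^{-3}.
\end{equation}

By Jensen's inequality, \eqref{ermakov} is preserved by mollification. The minimum points of the mollified functions converge to $s_0$, since $\ell$ is strictly convex. So we may assume that $\ell$ is smooth. For $s>s_0$ in $I$ we have $\ell'>0$, and \eqref{ermakov} shows that $\ell'^2+c^2\ell^{-2}$ is nondecreasing. Hence $\ell'^2\geq c^2(\ell_0^{-2}-\ell^{-2})$, which says that
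\[
\frac{d}{ds}\sqrt{\ell^2-\ell_0^2}\ \geq\ \frac c{\ell_0}.
\]
Integrating gives the first inequality of \eqref{comparison}. The case $s<s_0$ is symmetric.

Thus $\ell(s)$ is at least the length of the vector $(\ell_0,\,c(s-s_0)/\ell_0)$. The determinant of the two vectors attached to $s$ and $s'$ is $c(s'-s)$. This gives the second inequality.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
The function $u=\frac12\nu_Y^2$ is continuous on $\A^\circ$, and \eqref{hessian} is linear with constant coefficients. By mollification, \eqref{hessian} therefore restricts to any plane in a real period chart.

(a) We may assume $p\cdot q\neq0$. Extend the segment slightly beyond its ends. The spectral curve $x\,\phi^{s/x}$ has real period class $xp+s(q-p)$. So $(x,s)\mapsto u(x\,\phi^{s/x})$ satisfies the hypotheses of Lemma \ref{plane}, with $I=[0,1]$ and $c=|p\cdot q|$. The second inequality of \eqref{comparison} gives (a).

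For (b) and (c), the functions $\phi\mapsto\nu_Y(z\phi)$ are plurisubharmonic and $\|\phi\|$ is continuous. By Lemma \ref{approach} we may assume $\phi\in\A^\circ$. Scaling identifies $\Sigma_{z\phi}$ with $\Sigma_\phi$, and the real period class of $z\phi$ becomes $[\re(z\lambda)]$. This is real linear in $z$, and
\[
\big|[\re(z\lambda)]\cdot[\re(w\lambda)]\big|=|\im(\bar zw)|\,\|\phi\|^2 .
\]

(b) If $\im(\bar zw)\neq0$, then $((1-s)z+sw)\phi$ is a straight segment, and we apply (a).

(c) The function $z\mapsto u(z\phi)$ satisfies \eqref{star} on $\cc^*$ with $c=\|\phi\|^2$. This condition is preserved by rotations and by averages. So it also holds for
\[
\tilde u(z)=\frac1d\sum_{k=1}^du(\zeta^kz\phi).
\]
Let $z_0$ minimize $\tilde u$ on the unit circle, and put $\ell_0^2=2\tilde u(z_0)$. By homogeneity, $s\mapsto\tilde u(z_0(1+is))$ has its minimum at $s=0$. The first inequality of \eqref{comparison}, with $s=\tan\theta$, gives
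\[
2\tilde u(z_0e^{i\theta})\ \geq\ \ell_0^2\cos^2\theta+\frac{c^2}{\ell_0^2}\sin^2\theta
\]
for $|\theta|<\pi/2$, and also for $\theta=\pi/2$ by continuity. Since $d\geq4$, we may take $\theta=2\pi/d$. The left side then equals $\ell_0^2$, so $\ell_0^2\geq c$. Therefore $2\tilde u(1)\geq\|\phi\|^2$, which is (c).

Finally, $\nu_X(\phi)$ and $\nu_X(i\phi)$ are both at most $\|\phi\|$ by \eqref{upper}, and their product is at least $\|\phi\|^2$ by (b). Hence $\nu_X(\phi)=\|\phi\|$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{RS}]
The upper bound is \eqref{upper}. The lower bound follows from Theorem \ref{main}(b) and \eqref{upper} for $i\phi$. The squares of the two bounds have the same first order expansion in $\mu$, namely the one stated.
\end{proof}

\subsection{Construction of the buildings}

\begin{proof}[Proof of Theorem \ref{buildings}]
Choose complex structures $Y_1,Y_2,\dots$ whose Beltrami coefficients are dense for the uniform norm. By Theorem \ref{exponent} and a diagonal argument, there is a sequence of values $t\to\infty$ along which
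\[
t^{-1}N_{Y_j}(\rho_t(m))\longrightarrow\nu_{Y_j}(\Char m)
\]
for all $j$ and all $m$ in a set $M'\subset M^\circ$ of full measure. The image of $M'$ has full measure in $\A$. By Lemma \ref{approach} there are $m_l\in M'$ such that $\Char(m_l)\to\phi$ and $\nu_{Y_j}(\Char m_l)\to\nu_{Y_j}(\phi)$ for all $j$.

Let $K_l$ be the metric given by Lemma \ref{normal} for $m_l$ and $\delta=1/l$. Choose $t_l\geq l$ in our sequence so large that the conclusion of that lemma holds, and that the above convergence at $m_l$ has error less than $1/l$ for $j\leq l$. Put $\rho_l=\rho_{t_l}(m_l)$. Then
\begin{equation}\label{good}
t_l^{-1}N_Y(\rho_l)\longrightarrow\nu_Y(\phi)
\end{equation}
for $Y=Y_j$. The estimate \eqref{qc} passes to the exponents $\nu_Y$, so \eqref{good} holds for every $Y$.

The maps $h_l=h_{K_l}$ are $Ct_l$-Lipschitz. Let $\B_\phi$ be the asymptotic cone and $h=h_\phi$ the limit map. Lemma \ref{lift} and \eqref{good} give $E_Y(f)\geq\nu_Y(\phi)^2$ for every equivariant Lipschitz map $f$.

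It remains to identify $h$. The ordered eigenvalues of $t_l^{-1}dh_l(v)$ converge to the ordered numbers $\re\phi_j(v)$, uniformly for unit vectors $v$. Integrating along paths gives $g_h\leq\sum_j(\re\phi_j)^2$, so $E_X(h)\leq\|\phi\|^2$. But every equivariant Lipschitz map has $E_X\geq\nu_X(\phi)^2=\|\phi\|^2$. Hence
\begin{equation}\label{tensor}
g_h=\sum_j(\re\phi_j)^2\quad\text{almost everywhere},
\end{equation}
and $h$ minimizes $E_X$ among equivariant Lipschitz maps. The infimum over all equivariant maps of finite energy is the same \cite[Theorem 2.6.4]{KS93}. So $h$ is harmonic.

Suppose that a connected open set is mapped into an apartment. There $h$ is a harmonic map to a Euclidean space, so $dh=(\re\psi_1,\dots,\re\psi_r)$ with $\psi_j$ holomorphic. The sum of the $k$ largest entries of the vector valued distance is the logarithm of an operator norm on the $k$th exterior power. For $h_l$, it is therefore bounded by the integral along a path of the sum of the $k$ largest eigenvalues of $dh_l$. Passing to the limit and differentiating, we find that for each tangent vector $v$ the vector $(\re\psi_j(v))_j$ is majorized by $(\re\phi_j(v))_j$. In other words, the first lies in the convex hull of the permutations of the second.

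By \eqref{tensor} and continuity, the two vectors have the same Euclidean norm. By strict convexity of the norm, they agree up to order. Thus $\prod_j(s-\re\psi_j(v))=\prod_j(s-\re\phi_j(v))$ as polynomials in $s$ and $v$, and unique factorization gives $\{\psi_j\}=\{\phi_j\}$. So $h$ is a $\phi$-map.
\end{proof}

\begin{remark}
If $\phi=\Char(m)$ with $m\in M'$, we can take $m_l=m$ for all $l$. So for almost every Higgs bundle, $\B_\phi$ can be taken to be a limit of its own WKB problem.
\end{remark}

\begin{proof}[Proof of Corollary \ref{least}]
(a) The pullback tensor of $(h_\phi,h_{i\phi})$ is the conformal metric $\sum_j|\phi_j|^2$, of area $\|\phi\|^2$. For any equivariant Lipschitz map $(f,f')$ and any $Y$, Theorems \ref{buildings} and \ref{main}(b) give
\[
\tfrac12\big(E_Y(f)+E_Y(f')\big)\ \geq\ \nu_Y(\phi)\,\nu_Y(i\phi)\ \geq\ \|\phi\|^2 .
\]
Now apply Lemma \ref{area}.

(b) The symmetry forces $\sum_j\phi_j^2=0$. So $h_\phi$ has pullback tensor $\frac12\sum_j|\phi_j|^2$, and area $\frac12\|\phi\|^2$. All the terms in Theorem \ref{main}(c) are equal, so $\nu_Y(\phi)\geq\|\phi\|$ for every $Y$. We conclude by Theorem \ref{buildings} and Lemma \ref{area}.
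\end{proof}

\section{Outlook}

By Corollary \ref{least}, the area of a spectral curve can be read off from the two actions of $\Gamma$ on $\B_\phi$ and $\B_{i\phi}$, with no reference to a complex structure. The Riemann surface $X$ minimizes a function on Teichm\"uller space which is defined by these two actions. For trees, Gardiner and Masur \cite{GM91} prove more: the pair determines $X$ and $\phi$.

\begin{question}
For a smooth spectral curve, is $X$ the only point of Teichm\"uller space at which $\nu_Y(\phi)=\nu_Y(i\phi)=\|\phi\|$?
\end{question}

Our argument does not decide this, because it uses the Hessian of $\nu_Y^2$ only along one plane. The restriction $d\geq4$ also comes from working in that plane: the comparison in Lemma \ref{plane} reaches only a right angle from the minimum point.

\begin{question}
Does Theorem \ref{main}(c) hold for $d=3$?
\end{question}

\end{document}
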